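\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RZ}{\mathbb R\mathcal Z}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Ent}{\mathbf H}

\begin{document}

\title[Small covers and Ricci curvature]{Small covers, Ricci curvature and the first mod 2 Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Small cover, real moment-angle manifold, Ricci curvature, heat kernel, polynomial Freiman--Ruzsa theorem}

\begin{abstract}
We prove that if an $n$-dimensional small cover has nonnegative Ricci curvature, then its polytope is the product of a cube and a $2$-neighborly polytope, and has fewer than $1001n$ facets. The bound on facets comes from a general theorem: a closed $n$-manifold of almost nonnegative Ricci curvature has first $\Z_2$-Betti number less than $1000n$. The linear order is optimal. As an application, we find small covers with finite fundamental group and positive scalar curvature which carry no metric of nonnegative Ricci curvature.
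\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be a simple convex $n$-polytope with $m$ facets, $n\ge1$. Davis and Januszkiewicz~\cite{DJ} attached to $P$ a closed $n$-manifold $\RZ_P$ with an action of $(\Z_2)^m$ and orbit space $P$, the \emph{real moment-angle manifold}. The quotients of $\RZ_P$ by freely acting subgroups of rank $m-n$ are the \emph{small covers} over $P$. Every small cover $M$ over $P$ satisfies
\begin{equation}\label{eq:b1}
 b_1(M;\Z_2)=m-n .
\end{equation}
We call $P$ \emph{$2$-neighborly} if any two of its facets meet, and we count a point as $2$-neighborly.

Kuroki, Masuda and Yu~\cite{KMY} proved that a small cover which is an infra-solvmanifold, in particular a flat one, lies over a cube and is a real Bott manifold. They also showed that positive Ricci curvature forces $P$ to be $2$-neighborly, and asked which small covers have positive or nonnegative Ricci curvature. The answer is known in dimension at most $3$ (see~\cite{KMY,WY}). For invariant metrics of nonnegative \emph{sectional} curvature, $P$ must be a product of simplices (see~\cite{FG,YM}). We obtain the following restrictions in all dimensions.

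\begin{thm}\label{thm:A}
Let $P$ be a simple $n$-polytope with $m$ facets.
\begin{itemize}
\item[(i)] If $\RZ_P$ or a small cover over $P$ has a metric with $\Ric\ge0$, then $P$ is combinatorially $[0,1]^l\times Q$ with $Q$ $2$-neighborly $\mathrm{(see\ Corollary~\ref{cor:split})}$.
\item[(ii)] If a small cover over $P$ has a metric with $\Ric\ge0$, then $m<1001n$ $\mathrm{(see\ Corollary~\ref{cor:facets})}$.
\item[(iii)] If $\RZ_P$ or a small cover over $P$ has a metric with $\Ric\ge0$ which is invariant under the canonical action, then $m<4.4n$ $\mathrm{(see\ Theorem~\ref{thm:inv})}$.
\end{itemize}
\end{thm}

Part (i) follows from a topological statement, Theorem~\ref{thm:split}, which extends the infra-solvmanifold theorem of~\cite{KMY} to manifolds that are not aspherical. Part (ii) is a case of our main result, which concerns arbitrary closed manifolds.

\begin{thm}\label{thm:B}
For each $n\ge 1$ there is $\varepsilon(n)>0$ with the following property. Let $X$ be a closed connected Riemannian $n$-manifold with $\Ric\cdot\diam(X)^2\ge-\varepsilon(n)$.
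\begin{itemize}
\item[(i)] If $(\Z_2)^k$ acts effectively on $X$ by isometries, then $k<1000n$.
\item[(ii)] $b_1(X;\Z_2)<1000n$.
\end{itemize}
\end{thm}

A flat torus has $k=2n$ and $b_1=n$, so both bounds have the optimal order. For real coefficients, $b_1\le n$ is the theorem of Bochner, Gromov and Gallot. The closest earlier result for $\Z_2$ is due to Kapovitch and Wilking~\cite[Theorem~3]{KW}, who bound the number of generators of $\pi_1(X)$ by a constant $C(n)$. Their proof is by contradiction and compactness, and gives no value for $C(n)$. We know of no earlier explicit bound on $b_1(X;\Z_2)$ under $\Ric\ge0$.

An explicit bound is essential for small covers. In each dimension only finitely many of them have finite fundamental group, so an unspecified $C(n)$ excludes none.

\begin{thm}\label{thm:C}
In every sufficiently large dimension there is a small cover which has finite fundamental group and a metric of positive scalar curvature, but no metric with $\Ric\ge0$ $\mathrm{(see\ Proposition~\ref{prop:examples})}$.
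\end{thm}

We expect that the sharp form of Theorem~\ref{thm:A}(ii) and (iii) is $m\le 2n$. We do not prove this.

The proof of Theorem~\ref{thm:B} has two outside ingredients. One is the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao~\cite{GGMT}. It shows that, at each point and scale, the heat flow spreads over an orbit roughly like the uniform measure on a subgroup. The other is the monotonicity of the Fisher information of the heat kernel, a static form of a result of Chow and Koirala~\cite{CK}. We apply it to the quotients by these subgroups. The subgroup depends on the point, and Lemma~\ref{lem:key} is the step that controls this dependence.

Section 2 treats the cube factors of $P$. Section 3 contains the heat kernel estimates, and Section 4 proves Theorem~\ref{thm:B}. In Section 5 we return to small covers and state the remaining problems.

\section{Right-angled Coxeter groups and cube factors}

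Let $W$ be the Coxeter group with one involutive generator for each facet of $P$, in which two generators commute when the facets meet. Let $K$ be the nerve of the facets. By~\cite{DJ}, the fundamental groups of $\RZ_P$ and of the small covers over $P$ have finite index in $W$. Their common universal cover $\mathcal U$ is glued from copies of $P$ indexed by $W$. Davis's formula~\cite[Chapter~8]{Davis} reads
\begin{equation}\label{eq:davis}
 H_*(\mathcal U;\Z)\cong\bigoplus_{w\in W}H_*(P,P^{\mathrm{In}(w)};\Z).
\end{equation}
Here $\mathrm{In}(w)$ is the set of generators with which a reduced word for $w$ can end, and $P^\tau$ is the union of the facets in $\tau$.

\begin{thm}\label{thm:split}
Let $M$ be $\RZ_P$ or a small cover over $P$. The following are equivalent.
\begin{itemize}
\item[(i)] $\pi_1(M)$ has no free subgroup of rank two, and the universal cover of $M$ has finitely generated homology.
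\item[(ii)] $P$ is combinatorially $[0,1]^l\times Q$ with $Q$ $2$-neighborly.
\end{itemize}
In this case the universal cover is homeomorphic to $\R^l\times\RZ_Q$.
\end{thm}

\begin{proof}
Under (ii) we have $\RZ_P=T^l\times\RZ_Q$, and $\RZ_Q$ is simply connected by \cite[Proposition~2.1]{KMY}. This gives (i) and the last assertion.

Assume (i). Then $W$ has no free subgroup of rank two. If a facet missed two other facets, the three would generate $\Z_2*(\Z_2)^2$ or $\Z_2*\Z_2*\Z_2$, and both contain such a subgroup. So the missing edges of $K$ are mutually disjoint pairs $\{a_i,b_i\}$, $1\le i\le l$, and $W\cong (\Z_2*\Z_2)^l\times(\Z_2)^{m-2l}$.

Let $\tau$ be a minimal non-face of $K$ with $|\tau|\ge3$. It contains no pair $\{a_i,b_i\}$. Suppose that it meets one, say $a_1\in\tau$. The elements $w_j=(a_1b_1)^j\prod_{s\in\tau}s$, $j\ge0$, are distinct and satisfy $\mathrm{In}(w_j)=\tau$. By the nerve lemma $P^\tau\simeq S^{|\tau|-2}$. So each $w_j$ contributes a nonzero summand to~\eqref{eq:davis}, contrary to (i).

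Hence every minimal non-face other than the pairs avoids all $a_i$ and $b_i$. Thus $K$ is the join of $l$ copies of $S^0$ and the full subcomplex $K'$ on the remaining vertices. Now $K'$ is the link of $\{a_1,\dots,a_l\}$, so it is the nerve of the face $Q=a_1\cap\dots\cap a_l$. Any two vertices of $K'$ are joined, which proves (ii).
\end{proof}

If $M$ is an infra-solvmanifold, then (i) holds and $\mathcal U$ is contractible. So $Q$ is a point and $P$ is a cube, as in \cite[Theorem~1.1]{KMY}.

\begin{cor}\label{cor:split}
If $\RZ_P$ or a small cover over $P$ has a metric with $\Ric\ge0$, then $P$ is combinatorially $[0,1]^l\times Q$ with $Q$ $2$-neighborly.
\end{cor}

\begin{proof}
By Cheeger and Gromoll~\cite{CG}, the fundamental group is virtually abelian and the universal cover is the product of a Euclidean space and a closed manifold. Apply Theorem~\ref{thm:split}.
\end{proof}

\section{Heat kernel, entropy and Fisher information}

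In this section and the next, $X$ is a closed connected $n$-manifold with $\Ric\ge-\kappa$, where $\kappa\ge0$. The group $\Gamma\cong(\Z_2)^k$ acts effectively by isometries, and $N=\log|\Gamma|$. We normalize the volume measure to have mass one, and a bar denotes the mean over $X$. Let $p_t(x,y)$ be the kernel of $e^{t\Delta}$ for this measure.

We use two standard facts. First, for $d\mu=p_t(x,y)\,dy$ and smooth $f$,
\begin{equation}\label{eq:poincare}
 \frac{1-e^{-2\kappa t}}{\kappa}\,|\nabla e^{t\Delta}f|^2(x)\le\operatorname{Var}_\mu f\le\frac{e^{2\kappa t}-1}{\kappa}\int|\nabla f|^2d\mu ,
\end{equation}
where both coefficients mean $2t$ if $\kappa=0$ (see \cite[Theorem~4.7.2]{BGL}). Second, there are linear maps $R_t(x,y)\colon T_yX\to T_xX$ of norm at most $e^{\kappa t}$ such that
\begin{equation}\label{eq:R}
 \nabla e^{t\Delta}f(x)=\int R_t(x,y)\nabla f(y)\,p_t(x,y)\,dy .
\end{equation}
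Here $R_tp_t$ is the heat kernel on $1$-forms, and the norm bound is the domination theorem of~\cite{HSU}.

For a subgroup $\Lambda\le\Gamma$ put $p^\Lambda_t(x,y)=|\Lambda|^{-1}\sum_{h\in\Lambda}p_t(x,hy)$. This kernel is symmetric and $\Lambda$-invariant in each variable. It is also invariant under the diagonal action of $\Gamma$. We write $1$ for the trivial subgroup. Define
\begin{gather*}
 E_\Lambda(x,t)=\int p_t^\Lambda\log p_t^\Lambda\,dy,\\
 F_\Lambda(x,t)=\int|\nabla_x\log p_t^\Lambda|^2p_t^\Lambda\,dy,\qquad
 I_\Lambda(x,t)=\int|\nabla_y\log p_t^\Lambda|^2p_t^\Lambda\,dy .
\end{gather*}
These are $\Gamma$-invariant functions of $x$. Symmetry and the heat equation give
\begin{equation}\label{eq:evol}
 \bar F_\Lambda=\bar I_\Lambda,\qquad \partial_tE_\Lambda=-I_\Lambda,\qquad(\Delta-\partial_t)E_\Lambda=F_\Lambda .
\end{equation}
For $\Lambda\le\Lambda'$, averaging the cross term over $\Lambda'$ gives
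\begin{equation}\label{eq:pyth}
 I_\Lambda-I_{\Lambda'}=\int\bigl|\nabla_y\log p_t^\Lambda-\nabla_y\log p_t^{\Lambda'}\bigr|^2p_t^\Lambda\,dy\ge0 .
\end{equation}
The same holds for $F$, with $\nabla_x$ in place of $\nabla_y$.

The first part of the next lemma is in \cite[Section~2]{Ko}. The second is the static analogue, for a quotient, of the monotonicity in~\cite{CK}. Related heat kernel methods are used in~\cite{Ge}.

\begin{lem}\label{lem:mono}
For every $\Lambda$ we have, pointwise on $X$,
\[
 tF_\Lambda\le\frac n2+n\kappa t,\qquad \partial_t(tF_\Lambda)\le\kappa tF_1 .
\]
\end{lem}

\begin{proof}
Fix $x$ and a unit vector $v\in T_xX$. Let $f(y)=\partial_v\log p^\Lambda_t(x,y)$ and $J=\int f^2p_t^\Lambda\,dy$. Summing $J$ over an orthonormal basis gives $F_\Lambda$. Since $f$ is $\Lambda$-invariant, we have $\int f\,d\mu=0$ and $J=\operatorname{Var}_\mu f$.

For $\Lambda=1$, the derivative of $e^{t\Delta}f$ at $x$ in the direction $v$ equals $J$. The left inequality in~\eqref{eq:poincare} then gives $J\le\kappa/(1-e^{-2\kappa t})\le\frac1{2t}+\kappa$. As $F_\Lambda\le F_1$, the first claim follows.

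For any $\Lambda$, both $p^\Lambda_t$ and $fp_t^\Lambda$ solve the heat equation in $y$. Hence, by the right inequality in~\eqref{eq:poincare},
\[
 \partial_tJ=-2\int|\nabla f|^2d\mu\le-\frac{2\kappa}{e^{2\kappa t}-1}J\le-\Bigl(\frac1t-\kappa\Bigr)J .
\]
So $\partial_t(tF_\Lambda)\le\kappa tF_\Lambda\le\kappa tF_1$.
\end{proof}

Put $u_\Lambda(t)=t\bar I_\Lambda(t)$. The integral of $u_\Lambda\,dt/t$ converges at infinity by~\eqref{eq:evol}. So for $0<a<b$, Lemma~\ref{lem:mono} gives
\begin{equation}\label{eq:budget}
 \limsup_{\epsilon\to0}\int_\epsilon^\infty\bigl(u_\Lambda(at)-u_\Lambda(bt)\bigr)\frac{dt}t
 =\limsup_{\epsilon\to0}\int_{a\epsilon}^{b\epsilon}u_\Lambda\frac{dt}t\le\frac n2\log\frac ba .
\end{equation}
All errors caused by $\kappa$ will be bounded by the scale-invariant number
\[
 \omega=\int_0^\infty(e^{2\kappa t}-1)\bar I_1(t)\,dt ,
\]
which vanishes when $\kappa=0$.

\begin{lem}\label{lem:omega}
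There is $\varepsilon_0(n)>0$ such that $\kappa\diam(X)^2\le\varepsilon_0(n)$ implies $\omega\le1/100$.
\end{lem}

\begin{proof}
Scale so that $\diam X=1$, and assume $\kappa\le1$. The nonzero eigenvalues of $-\Delta$ satisfy $\lambda_j\ge c(n)j^{2/n}$ (see \cite[Theorem~3]{BBG}). So for $t\ge1$,
\[
 \int_t^\infty\bar I_1=\bar E_1(t)\le\iint p_t^2-1=\sum_{j\ge1}e^{-2\lambda_jt}\le Ce^{-ct},
\]
with positive constants depending only on $n$. Therefore
\[
 \omega\le\int_0^1(e^{2\kappa t}-1)\Bigl(\frac n{2t}+n\kappa\Bigr)dt+C\sum_{j\ge1}(e^{2\kappa(j+1)}-1)e^{-cj},
\]
and the right side tends to $0$ with $\kappa$.
\end{proof}

Set $D_\Lambda=I_1-I_\Lambda\ge0$. The next lemma compares $D_\Lambda$ at a point $z$ with $D_\Lambda$ at points around $z$, for a subgroup $\Lambda$ that may depend on $z$ in an arbitrary way. Its proof starts from the projection argument for Stam's inequality~\cite{Stam}.

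\begin{lem}\label{lem:key}
There is a function $\eta\ge0$ with $\int_0^\infty\eta(s)\,ds\le8(n\log2+\omega)$ such that the following holds. For every $s>0$ and every measurable $\Gamma$-invariant map $z\mapsto\Lambda(z)$ from $X$ to the set of subgroups of $\Gamma$,
\[
 \iint D_{\Lambda(z)}(y,s)\,p_s(z,y)\,dy\,dz\le8\int D_{\Lambda(z)}(z,2s)\,dz+\eta(s).
\]
\end{lem}

\begin{proof}
Give $X^3$ the probability measure $p_s(x,y)p_s(y,z)\,dx\,dy\,dz$. We work in the $L^2$ space of maps $Z$ with $Z(x,y,z)\in T_xX$. For $G$ equal to $1$, $\Gamma$ or $\Lambda=\Lambda(z)$, put
\begin{gather*}
 \xi^G=\nabla_x\log p^G_s(x,y),\qquad \chi^G=R_s(x,y)\nabla_y\log p^G_s(y,z),\\
 \zeta^G=\nabla_x\log p^G_{2s}(x,z).
\end{gather*}
There are two orthogonality relations.
\begin{itemize}
\item[(a)] $\xi^1-\xi^G\perp Z$ if $Z(x,hy,hz)=Z(x,y,z)$ for all $h\in G$.
\item[(b)] $\chi^1-\chi^G\perp Z$ if $Z(x,y,hz)=Z(x,y,z)$ for all $h\in G$.
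\end{itemize}
To prove (a), restrict to one of the $\Gamma$-invariant sets of $z$ on which $G$ is constant. The substitution $(y,z)\mapsto(hy,hz)$ preserves $p_s(y,z)$, $Z$ and $\xi^G$. Averaging over $h\in G$ therefore turns both $\int\langle\xi^1,Z\rangle p_s(x,y)p_s(y,z)$ and $\int\langle\xi^G,Z\rangle p_s(x,y)p_s(y,z)$ into
\[
 \int\langle\nabla_xp_s^G(x,y),Z\rangle\, p_s(y,z).
\]
Relation (b) follows in the same way from the substitution $z\mapsto hz$.

Now let $G$ be $1$ or $\Gamma$, and put $e^G=\xi^G+\chi^G-2\zeta^G$. We have
\[
 \|\xi^G\|^2=\bar I_G(s),\qquad\|\chi^G\|^2\le e^{2\kappa s}\bar I_G(s),\qquad\|\zeta^G\|^2=\bar I_G(2s).
\]
Integrating first in $z$ shows that $\xi^G\perp\chi^G$. By the semigroup law and~\eqref{eq:R},
\[
 \int\xi^1p_s(x,y)p_s(y,z)\,dy=\nabla_xp_{2s}(x,z)=\int\chi^1p_s(x,y)p_s(y,z)\,dy .
\]
Together with (a) and (b), this shows that $\langle\xi^G,\zeta^G\rangle$ and $\langle\chi^G,\zeta^G\rangle$ both equal $\langle\zeta^1,\zeta^G\rangle=\|\zeta^G\|^2$. Hence
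\begin{align*}
 \|e^G\|^2&=\|\xi^G\|^2+\|\chi^G\|^2-4\|\zeta^G\|^2\\
 &\le(e^{2\kappa s}-1)\bar I_1(s)+\frac2s\bigl(u_G(s)-u_G(2s)\bigr).
\end{align*}
By~\eqref{eq:budget}, the function $\eta(s)=4\|e^1\|^2+4\|e^\Gamma\|^2$ has the stated integral bound. It does not depend on the map $\Lambda$.

Put $a=\xi^1-\xi^\Lambda$ and $b=\zeta^1-\zeta^\Lambda$. By~\eqref{eq:pyth}, the assertion of the lemma is $\|a\|^2\le8\|b\|^2+\eta(s)$. By (a), $a$ is orthogonal to $\xi^\Lambda,\xi^\Gamma,\zeta^\Lambda$ and $\zeta^\Gamma$. Moreover $a$ depends on $z$ only through the $\Gamma$-invariant map $\Lambda(z)$, so (b) gives $a\perp\chi^1-\chi^\Gamma$. Therefore
\[
 \langle a,e^1-e^\Gamma\rangle=\|a\|^2-2\langle a,b\rangle .
\]
It follows that $\|a\|\le2\|b\|+\|e^1\|+\|e^\Gamma\|$. Squaring finishes the proof.
\end{proof}

\section{Elementary abelian $2$-groups and Ricci curvature}

Let $\Ent$ denote Shannon entropy. The \emph{Ruzsa distance} of two probability measures on $\Gamma$ is
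\[
 d[q;q']=\Ent(q*q')-\tfrac12\Ent(q)-\tfrac12\Ent(q').
\]
It is symmetric and nonnegative, and satisfies the triangle inequality (see~\cite{GGMT}). Let $U_\Lambda$ be the uniform measure on $\Lambda$.

\begin{thm}[Gowers--Green--Manners--Tao {\cite[Theorem~1.8]{GGMT}}]\label{thm:PFR}
For any probability measures $q,q'$ on $(\Z_2)^k$ there is a subgroup $\Lambda$ with $d[q;U_\Lambda]\le6\,d[q;q']$.
\end{thm}

We apply this to the measures
\[
 q^t_{x,y}(g)=\frac{p_t(x,gy)}{|\Gamma|\,p^\Gamma_t(x,y)},\qquad g\in\Gamma .
\]
Replacing $y$ by another point of its orbit translates $q^t_{x,y}$. Define
\[
 A_\Lambda=\log|\Gamma/\Lambda|-E_\Lambda+E_\Gamma,\qquad B_\Lambda=E_1-E_\Lambda,\qquad S(t)=\bar A_1(t).
\]
Then $B_\Lambda\ge0$ by convexity. Averaging over $\Gamma$ shows that
\begin{equation}\label{eq:Aent}
 A_\Lambda(x,t)=\int\Ent(q^t_{x,y}\bmod\Lambda)\,p_t(x,y)\,dy\ge0 .
\end{equation}
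By~\eqref{eq:evol},
\begin{equation}\label{eq:AB}
\begin{aligned}
 \partial_tA_\Lambda&=I_\Lambda-I_\Gamma,&(\partial_t-\Delta)A_\Lambda&=F_\Lambda-F_\Gamma,\\
 \partial_tB_\Lambda&=-D_\Lambda,&(\Delta-\partial_t)B_\Lambda&=F_1-F_\Lambda .
\end{aligned}
\end{equation}

In particular $S'=\bar I_1-\bar I_\Gamma\ge0$, and $S(\infty)=N$. Also $S(0+)=0$. Indeed, $A_1(x,t)\in[0,N]$ is the conditional entropy of $y$ given its orbit, when $y$ has density $p_t(x,\cdot)$. Almost every $x$ has a neighborhood disjoint from all its nontrivial translates. The mass of this neighborhood tends to $1$ as $t\to0$, so $A_1(x,t)\to0$ by Fano's inequality. Consequently
\begin{equation}\label{eq:frullani}
 \int_0^\infty\bigl(S(Tt)-S(t)\bigr)\frac{dt}t=N\log T\qquad(T\ge1).
\end{equation}

Order the finitely many subgroups of $\Gamma$, and let $\Lambda_t(z)$ be the first one that minimizes $A_\Lambda(z,t)+B_\Lambda(z,t)$. This choice is measurable in $(z,t)$ and $\Gamma$-invariant in $z$.

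\begin{lem}\label{lem:subgroup}
For every $t>0$,
\[
 \int\bigl(A_{\Lambda_t(z)}+B_{\Lambda_t(z)}\bigr)(z,t)\,dz\le14\bigl(S(2t)-S(t)\bigr).
\]
\end{lem}

\begin{proof}
We drop the superscript $t$ and put
\[
 \delta(z)=\iint d[q_{z,x};q_{z,y}]\,p_t(z,x)p_t(z,y)\,dx\,dy .
\]
Choose $x_0$ with $\int d[q_{z,x_0};q_{z,y}]p_t(z,y)\,dy\le\delta(z)$, and then $y_0$ with $d[q_{z,x_0};q_{z,y_0}]\le\delta(z)$. Theorem~\ref{thm:PFR} and the triangle inequality give a subgroup $\Lambda$ with
\[
 \int d[q_{z,y};U_\Lambda]\,p_t(z,y)\,dy\le7\delta(z).
\]
Now $d[q;U_\Lambda]=\Ent(q\bmod\Lambda)+\frac12\log|\Lambda|-\frac12\Ent(q)$ and $\log|\Lambda|-A_1=B_\Lambda-A_\Lambda$. So by~\eqref{eq:Aent} the left side equals $\frac12(A_\Lambda+B_\Lambda)(z,t)$.

It remains to show that $\bar\delta\le S(2t)-S(t)$. In the definition of $\delta$ we may replace $p_t$ by $p_t^\Gamma$, since the Ruzsa distance is translation invariant. For $g\in\Gamma$,
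\begin{align*}
 \int(q_{z,x}*q_{z,y})(g)\,p^\Gamma_t(z,x)p^\Gamma_t(z,y)\,dz
 &=|\Gamma|^{-2}\sum_{h\in\Gamma}p_{2t}(hx,hgy)\\
 &=q^{2t}_{x,y}(g)\,p^\Gamma_{2t}(x,y).
\end{align*}
Thus $q^{2t}_{x,y}$ is a mixture of the measures $q_{z,x}*q_{z,y}$. By concavity of entropy, the average of $\Ent(q_{z,x}*q_{z,y})$ over $z,x,y$ is at most $S(2t)$. The averages of $\Ent(q_{z,x})$ and $\Ent(q_{z,y})$ both equal $S(t)$.
\end{proof}

\begin{prop}\label{prop:main}
If $\omega\le1/100$, then $N<690n$.
\end{prop}

\begin{proof}
We average over all scales. For a family of nonnegative functions $Y_\Lambda(x,\tau)$, and for $r\ge0$ and $s>0$, put
\[
 \langle Y\rangle(r,s)=\int_0^\infty\!\!\int_X\bigl[e^{rt\Delta}Y_\Lambda(\cdot,st)\bigr](z)\Big|_{\Lambda=\Lambda_t(z)}\,dz\,\frac{dt}t .
\]
The subgroup is held fixed while $e^{rt\Delta}$ is applied. With $\tau$ denoting the time variable, define
\begin{gather*}
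 \alpha=\langle A_\Lambda\rangle,\qquad\beta=\langle B_\Lambda\rangle,\qquad\theta=\langle\tau D_\Lambda\rangle,\\
 \varphi=\langle\tau(F_\Lambda-F_\Gamma)\rangle,\qquad\psi=\langle\tau(F_1-F_\Lambda)\rangle .
\end{gather*}
The function $F_1-F_\Gamma$ does not depend on $\Lambda$, and its mean is $S'$. Hence
\begin{equation}\label{eq:sum}
 \varphi(r,s)+\psi(r,s)=N\qquad\text{for all }r,s .
\end{equation}
Lemma~\ref{lem:subgroup} and~\eqref{eq:frullani} give
\begin{equation}\label{eq:start}
 \alpha(0,1)+\beta(0,1)\le14N\log2\le10N .
\end{equation}
Let $L=250$ and $\mathcal J=[\frac12,\frac12e^L]$. We estimate
\[
 \Phi=\int_{\mathcal J}\varphi(\sigma,\sigma)\frac{d\sigma}\sigma
\]
from both sides. The relations derived from~\eqref{eq:AB} below are first obtained for fixed $z,t$ and then integrated. All their terms are nonnegative, so Tonelli's theorem applies.

\medskip\noindent\textbf{Step 1: a lower bound.}
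Differentiate $B_\Lambda(\cdot,st)$ and $e^{(2\sigma-s)t\Delta}B_\Lambda(\cdot,st)$ in $s$. By~\eqref{eq:AB} and~\eqref{eq:sum} we get
\begin{gather}
 \beta(0,e^L)+\int_1^{e^L}\theta(0,s)\frac{ds}s=\beta(0,1),\label{eq:b-1}\\
 \beta(\sigma,\sigma)=\beta(0,2\sigma)+\int_\sigma^{2\sigma}\psi(2\sigma-s,s)\frac{ds}s\le\beta(0,2\sigma)+N\log2 .\label{eq:b-2}
\end{gather}
Next, $(\Delta+\partial_t)B_\Lambda=F_1-F_\Lambda-2D_\Lambda$. Differentiating $e^{\sigma t\Delta}B_\Lambda(\cdot,\sigma t)$ in $\sigma$ therefore gives
\begin{equation}\label{eq:b-3}
 \beta(\tfrac12,\tfrac12)+\int_{\mathcal J}\psi(\sigma,\sigma)\frac{d\sigma}\sigma
 =\beta(\tfrac12e^L,\tfrac12e^L)+2\int_{\mathcal J}\theta(\sigma,\sigma)\frac{d\sigma}\sigma .
\end{equation}
Apply Lemma~\ref{lem:key} with $\Lambda=\Lambda_t$ and $s=\sigma t$, multiply by $\sigma t$, and integrate against $dt/t$. This yields
\[
 \theta(\sigma,\sigma)\le4\theta(0,2\sigma)+8(n\log2+\omega)\le4\theta(0,2\sigma)+6n .
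\]
Insert this and~\eqref{eq:b-2} into~\eqref{eq:b-3}, and use~\eqref{eq:b-1}. We obtain
\[
 \int_{\mathcal J}\psi(\sigma,\sigma)\frac{d\sigma}\sigma\le8\beta(0,1)+N\log2+12nL .
\]
By~\eqref{eq:sum} and~\eqref{eq:start},
\begin{equation}\label{eq:lower}
 \Phi\ge(L-81)N-12nL .
\end{equation}

\medskip\noindent\textbf{Step 2: an upper bound.}
Let $0<\rho<1$. By Lemma~\ref{lem:mono}, pointwise on $X$,
\begin{align*}
 \tau(F_\Lambda-F_\Gamma)(\tau)\le{}&\rho\tau(F_\Lambda-F_\Gamma)(\rho\tau)\\
 &+\bigl[\rho\tau F_\Gamma(\rho\tau)-\tau F_\Gamma(\tau)\bigr]+\kappa\int_{\rho\tau}^\tau vF_1(v)\,dv .
\end{align*}
Take $\tau=\sigma t$, apply $e^{\sigma t\Delta}$, put $\Lambda=\Lambda_t(z)$, and integrate in $z$. The last two terms do not involve $\Lambda$, so they become
\[
 u_\Gamma(\rho\tau)-u_\Gamma(\tau)+\kappa\int_{\rho\tau}^\tau u_1(v)\,dv .
\]
Integrate against $dt/t$ over $[\epsilon,\infty)$ and let $\epsilon\to0$. From~\eqref{eq:budget} and $2\kappa\int_0^\infty u_1\le\omega$ we find
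\begin{equation}\label{eq:phi-mono}
 \varphi(\sigma,\sigma)\le\varphi(\sigma,\rho\sigma)+\frac{n+\omega}2\log\frac1\rho .
\end{equation}

On the other hand, differentiating $e^{(T-s)t\Delta}A_\Lambda(\cdot,st)$ in $s$ and using $A_\Lambda\ge0$ gives
\[
 \int_0^T\varphi(T-s,s)\frac{ds}s\le\alpha(0,T).
\]
Since $0\le\partial_tA_\Lambda\le\partial_tA_1$, equations~\eqref{eq:frullani} and~\eqref{eq:start} imply
\[
 \alpha(0,T)\le10N+N\max(\log T,0).
\]
Now integrate~\eqref{eq:phi-mono} against $d\sigma/\sigma$ over $\mathcal J$ and against $d\rho/\rho$ over $[e^{-L'},1]$, where $L'>0$. Substitute $s=\rho\sigma$ and $T=\sigma+s$, and note that $1/\sigma\le2/T$. Then
\begin{equation}\label{eq:upper}
\begin{aligned}
 L'\Phi-\frac{n+\omega}4LL'^2&\le\int_{\mathcal J}\int_0^\sigma\varphi(\sigma,s)\frac{ds}s\frac{d\sigma}\sigma\\
 &\le2\int_{1/2}^{e^L}\alpha(0,T)\frac{dT}T\le(L^2+20L+20)N .
\end{aligned}
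\end{equation}

\medskip\noindent\textbf{Step 3: comparison.}
Suppose $N\ge690n$. Then~\eqref{eq:lower} gives $\Phi\ge169N-3000n\ge164N$. Also $(n+\omega)L/4\le0.092N$. With $L'=900$, the left side of~\eqref{eq:upper} is at least
\[
 (147600-74520)N=73080N .
\]
The right side is $67520N$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Put $\varepsilon(n)=4^{-1000n-1}\varepsilon_0(n)$. Part (i) holds even with $\varepsilon_0(n)$ in place of $\varepsilon(n)$, by Lemma~\ref{lem:omega} and Proposition~\ref{prop:main}, because $690<1000\log2$.

If $b_1(X;\Z_2)\ge1000n$, then $X$ has a connected regular cover with deck group $(\Z_2)^{1000n}$. The diameter of this cover is at most $2^{1000n+1}\diam X$. This contradicts the form of (i) just proved.
\end{proof}

\section{Ricci curvature of small covers and real moment-angle manifolds}

\subsection{Arbitrary metrics}

Theorem~\ref{thm:B}(ii) and~\eqref{eq:b1} give the following.

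\begin{cor}\label{cor:facets}
If a small cover $M$ over a simple $n$-polytope with $m$ facets has a metric with $\Ric\cdot\diam(M)^2\ge-\varepsilon(n)$, then $m<1001n$.
\end{cor}

A small cover over a $2$-neighborly polytope has fundamental group $(\Z_2)^{m-n}$ by \cite[Proposition~2.1]{KMY}. Its characteristic function is injective, so $m\le2^n-1$. We now show that $m$ can really be exponential in $n$. The construction uses the standard random choice of a cover-free family of sets (compare~\cite{EFF}).

\begin{prop}\label{prop:examples}
Let $n$ be sufficiently large and $c=\lfloor1.05^n\rfloor$. There is an $n$-dimensional small cover with fundamental group $(\Z_2)^{c+1}$ which has a metric of positive scalar curvature. It has no metric with $\Ric\cdot\diam^2\ge-\varepsilon(n)$.
\end{prop}

\begin{proof}
Choose subsets $\sigma_1,\dots,\sigma_c$ of $\{1,\dots,n\}$ at random, including each element in each subset independently with probability $1/3$. For distinct $h,i,j$, the condition
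\begin{equation}\label{eq:free}
 |\sigma_h\setminus(\sigma_i\cup\sigma_j)|\ge3
\end{equation}
fails with probability at most $n^2(23/27)^{n-2}$. Since $1.05^3\cdot23/27<1$, for large $n$ some choice satisfies~\eqref{eq:free} for all such triples.

Let $K_0$ be the boundary of the simplex on $\{0,\dots,n\}$. Let $K_j$ be the stellar subdivision of $K_{j-1}$ at $\sigma_j$, with new vertex $v_j$. Its faces are the faces $\tau\not\supset\sigma_j$ of $K_{j-1}$, together with the sets $\tau\cup\{v_j\}$ for which $\tau\not\supset\sigma_j$ and $\tau\cup\sigma_j\in K_{j-1}$. This is well defined, because $\sigma_j$ contains no other $\sigma_h$ and so is still a face of $K_{j-1}$.

We claim that any two vertices of $K_j$ are joined. No edge is ever removed, as $|\sigma_j|\ge3$. So it suffices to show that $\sigma_j\cup\{w\}\in K_{j-1}$ for each vertex $w$ of $K_{j-1}$.

If $w\in\{0,\dots,n\}$, then by~\eqref{eq:free} this set is a face of $K_0$ containing no other $\sigma_h$, and hence it survives. If $w=v_i$ with $i<j$, then $\sigma_i\cup\sigma_j\in K_{i-1}$ by~\eqref{eq:free}. Hence $\sigma_j\cup\{v_i\}\in K_i$, and this face survives to $K_{j-1}$. The claim follows.

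The corresponding star subdivisions of the fan of $\mathbb{CP}^n$ define a smooth projective toric variety. Its real locus $M$ is a small cover over a $2$-neighborly polytope with $n+1+c$ facets. So $\pi_1(M)\cong(\Z_2)^{c+1}$, and Corollary~\ref{cor:facets} gives the last assertion once $c+1\ge1000n$.

Finally, $M$ arises from $\R\mathbb P^n$ by successive real blow-ups along closed submanifolds of codimension $|\sigma_j|\ge3$. Blowing up a submanifold with normal bundle $\nu$ amounts to taking the connected sum with $\mathbb P(\nu\oplus\R)$ along that submanifold. This projective bundle has positive scalar curvature, as one sees by shrinking its round fibers. Connected sums along submanifolds of codimension at least three preserve positive scalar curvature~\cite{SY}. So $M$ has such a metric.
\end{proof}

\subsection{Invariant metrics}

For invariant metrics a direct argument gives a much smaller constant. Here we use the standard equivariant smooth structure of \cite[Section~3]{KMY}.

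\begin{thm}\label{thm:inv}
Let $P$ be a simple $n$-polytope with $m$ facets. If $\RZ_P$ or a small cover over $P$ has an invariant metric with $\Ric\ge0$, then $m<4.4n$.
\end{thm}

\begin{proof}
An invariant metric on a small cover lifts to an invariant metric on $X=\RZ_P$, so we work on $X$. The $i$th generator of $(\Z_2)^m$ is a reflection. Its mirror is the preimage of the $i$th facet and separates $X$ into two halves. Recording the halves gives a map $\operatorname{sgn}\colon X\to\{\pm1\}^m$, defined off the mirrors and uniformly distributed.

Choose $x,y\in X$ independently and uniformly. Almost surely they lie on no mirror and are joined by a unique minimizing geodesic $\gamma\colon[0,1]\to X$. This geodesic meets each mirror at most once. Otherwise, reflecting the arc between two meeting points would give a second minimizing curve, unless $\gamma$ lay in the mirror.

For fixed $x$ and $0<t\le1$, the map $y\mapsto\gamma(t)$ is injective off the cut locus. Its Jacobian is at least $t^n$ by Bishop's comparison theorem. So replacing $(x,y)$ by $(x,\gamma(t))$ multiplies an upper bound for the joint density by at most $t^{-n}$. The same holds with the endpoints exchanged.

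Put $z_j=\gamma(j/4)$. Contract by the factor $(j+1)/4$ towards $x$, and then by the factor $1/(j+1)$ towards $z_{j+1}$. This shows that $(z_j,z_{j+1})$ has density at most $4^n$ for $0\le j\le3$. Hence $V_j=\operatorname{sgn}(z_j)\operatorname{sgn}(z_{j+1})$ takes each value with probability at most $4^n2^{-m}$, and
\[
 \Ent(V_j)\ge(m-2n)\log2 .
\]

Each mirror is crossed with probability $1/2$, and then in just one of the four steps. So for some $j$ the expected number of entries $-1$ in $V_j$ is at most $m/8$. Subadditivity and concavity of entropy give
\[
 \Ent(V_j)\le m\Bigl(\frac18\log8+\frac78\log\frac87\Bigr)<0.544\,m\log2 .
\]
Therefore $0.456\,m<2n$, which implies $m<4.4n$.
\end{proof}

\begin{exam}
Let $P$ be dual to a $4$-dimensional cyclic polytope with at least $18$ vertices. Then $\RZ_P$ is simply connected, but it has no invariant metric with $\Ric\ge0$.
\end{exam}

Real Bott manifolds are flat and have $m=2n$. Products of real projective planes have $\Ric>0$ and $m=3n/2$. So the bounds in Corollary~\ref{cor:facets} and Theorem~\ref{thm:inv} can be improved only in their constants. The following sharp statements remain open.

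\medskip\noindent\textbf{Problem 1.} Does a small cover with $\Ric\ge0$ satisfy $m\le2n$, with equality only for real Bott manifolds?

\medskip\noindent\textbf{Problem 2.} Does every closed $n$-manifold with $\Ric\ge0$ satisfy $b_1(\,\cdot\,;\Z_2)\le n$?

\medskip
For flat manifolds, a positive answer to Problem 2 would follow from the conjecture of Dekimpe and Penninckx that an $n$-dimensional Bieberbach group is generated by $n$ elements (see~\cite{Chung}).

\end{document}
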